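\documentclass[12pt]{amsart}
\usepackage{amsthm,amscd,amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
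\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title[Gersten's conjecture for henselian rings]{A form of Gersten's conjecture for singular and ramified henselian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each $K$-group with finite coefficients of a Noetherian henselian local ring, $F$-finite modulo its residue characteristic, embeds into the corresponding $K$-group of an Artinian ring. The singularities and the characteristic are arbitrary. For such rings and coefficients this proves all the analogues of Gersten's conjecture proposed by Krishna and Morrow, and it shows that the failure of Gersten injectivity for ramified regular rings is detected infinitesimally near the ramification locus. We also obtain integral statements in characteristic $p$, and counterexamples in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

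The injectivity part of Gersten's conjecture asserts that the $K$-groups of a regular local ring embed into those of its field of fractions. This is true if the ring contains a field \cite{Quillen,Panin}, and it is true with finite coefficients if the ring is unramified \cite{Skalit}. It is false for singular rings. It is now known to be false for ramified regular rings too, both with finite coefficients \cite{Feld} and integrally \cite{OpenAI}.

Krishna and Morrow \cite{KM} suggested that the classes lost on the regular locus should reappear on thickenings of the singular locus, and they asked for a general form of Gersten's conjecture which would express this. The purpose of this paper is to prove such a form for henselian rings. As in primary decomposition, the field of fractions is replaced by an Artinian ring.

\begin{thm}\label{thm:A}
Let $A$ be a Noetherian henselian local ring and let $m,n\ge1$. Assume that $A/pA$ is $F$-finite for each prime $p$ dividing $m$. Then there are prime ideals $\fp_1,\dots,\fp_t$ of $A$ and an integer $r\ge1$ such that the map
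\[
K_n(A;\Z/m)\To\bigoplus_{i=1}^tK_n(A_{\fp_i}/\fp_i^r;\Z/m)
\]
is injective.
\end{thm}

If $m$ is invertible in $A$, this is contained in Gabber's rigidity theorem \cite{Gabber}, so the content lies at the residue characteristic $p$. The finiteness hypothesis then holds for every excellent ring whose residue field $k$ satisfies $[k:k^p]<\infty$ \cite{Kunz}. We deduce Theorem \ref{thm:A} from the following statement of Artin--Rees type, in which $A$ need not be local.

\begin{thm}\label{thm:B}
Let $(A,I)$ be a Noetherian henselian pair and let $m,n\ge1$. Assume that $A/pA$ is $F$-finite for each prime $p$ dividing $m$. Then there are a finite set $\Sigma\subseteq V(m)\setminus V(I)$ and an integer $r\ge1$ with the following property: any element of $K_n(A,I^r;\Z/m)$ which dies in $K_n(A_\fp/\fp^r;\Z/m)$ for all $\fp\in\Sigma$ also dies in $K_n(A,I;\Z/m)$.
\end{thm}

\begin{cor}\label{cor:C}
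Let $A,I,m,n$ be as in Theorem \ref{thm:B}.
\begin{enumerate}
\item[(i)] For $r\gg0$ the following map is injective:
\[
K_n(A;\Z/m)\To K_n(A/I^r;\Z/m)\oplus K_n(\Spec A\setminus V(I);\Z/m).
\]
All four injectivity assertions of \cite[\S2]{KM} hold with $\Z/m$-coefficients.
\item[(ii)] Suppose that $A$ is a regular local ring of mixed characteristic $(0,p)$, that $m=p^s$, and that $V(I)$ contains the singular locus of $\Spec A/pA$. Then for $r\gg0$ the following map is injective:
\[
K_n(A;\Z/p^s)\To K_n(A/I^r;\Z/p^s)\oplus K_n(\Frac A;\Z/p^s).
\]
\item[(iii)] For each $r$ there is $r'\ge r$ such that $K_n(A/I^{r'};\Z/m)$ and $K_n(A;\Z/m)$ have the same image in $K_n(A/I^r;\Z/m)$. If $A$ is $I$-adically complete, then
\[
K_n(A;\Z/m)\cong\varprojlim_rK_n(A/I^r;\Z/m).
\]
\end{enumerate}
\end{cor}

Part (ii) corrects Gersten's conjecture in the setting of Feld's counterexample. For instance, it shows that the kernel of $K_n(A;\Z/p^s)\to K_n(\Frac A;\Z/p^s)$ is finite when the residue field is finite and $A/pA$ has an isolated singularity. Part (iii) removes the $\varprojlim^1$ term from the continuity theorem of Clausen, Mathew and Morrow \cite[Thm.~F]{CMM}.

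In characteristic $p$ we can go beyond finite coefficients.

\begin{thm}\label{thm:D}
Let $A$ be a Noetherian, $F$-finite, henselian local $\F_p$-algebra and let $n\ge1$.
\begin{enumerate}
\item[(i)] There is an Artinian ring $\Lambda=\prod_{i=1}^tA_{\fp_i}/\fp_i^r$ such that $K_n(A)\to K_n(\Lambda)$ is injective on the torsion subgroup.
\item[(ii)] The statement of the Krishna--Morrow conjecture \cite[Conj.~1.2]{KM} holds for $A$ in degree $n$. That is, if $X\to\Spec A$ is proper, $X$ is regular, and the map is an isomorphism outside a closed subscheme $V(I)$ with preimage $Y$, then
\[
K_n(A,I)\To K_n(A/I^r,I/I^r)\oplus K_n(X,Y_\red)
\]
is injective for $r\gg0$.
\item[(iii)] Assume Parshin's conjecture over finite fields of characteristic $p$. Then $\Lambda$ can be chosen so that $K_n(A)\to K_n(\Lambda)$ is injective.
\end{enumerate}
\end{thm}

The henselian hypothesis cannot be dropped from Theorem \ref{thm:A} (Example \ref{ex:node}). In characteristic zero its integral analogue is false, even for a complete normal surface singularity (Example \ref{ex:cusp}). We also disprove, for non-henselian rings, the assertion (4)$_n$ which was conjectured in \cite{KM} (Example \ref{ex:A2}). Our results leave aside the divisible classes in mixed characteristic, and they do not address the integral conjecture \cite[Conj.~1.2]{KM} for $\Q$-algebras.

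The idea of combining generic and infinitesimal information goes back to a conjecture of Morrow on complete local rings of dimension one, which he proved for reduced $\Q$-algebras \cite{Morrow12}. In higher dimensions, Krishna and Morrow proved their conjecture for quasi-excellent $\Q$-algebras when $n\le2$ or $Y_\red$ is regular, and they obtained the integral version of the injection in Corollary \ref{cor:C}(i) for cones over smooth varieties of characteristic zero. Those arguments pass through a desingularization. The proof of Theorem \ref{thm:B} does not.

By Noetherian induction it is enough to treat an ideal generated by an element $f$ which vanishes on as large a closed set as we please. By \cite{CMM} we may replace $K$-theory by topological cyclic homology $TC$. We show that, over a dense open set, the homotopy sheaves of $TC/p^s$ on Kato's relatively perfect site are built from smooth unipotent groups. If the theorem failed, a sequence of counterexamples would define a non-zero class over a reduced power of $A$, relative to the ideal of elements divisible by all powers of $f$. Hensel's lemma identifies that class with a point of the unipotent groups, and such a point is determined by its generic value.

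The facts about unipotent groups which we need are, over a field, due to Kato \cite{Kato86} and Bertapelle--Suzuki \cite[\S8]{BS}; we reprove them in a form which spreads out. The use of reduced powers is modelled on the ultraproduct proofs of strong Artin approximation. The proof of Theorem \ref{thm:D} adapts the weight argument of \cite{KM}, with Frobenius in place of the Adams operators.

\subsection{Notations and hypotheses}
All rings are commutative, and $K$ denotes non-connective $K$-theory. In positive degrees, also with finite coefficients, it agrees with connective $K$-theory. For a functor $E$ to spectra, $E(A,I)$ is the fibre of $E(A)\to E(A/I)$, and $E(A,f)=E(A,fA)$. An element \emph{dies} in a group if its image there is zero. A spectrum is $N$-connective if its homotopy vanishes in degrees $<N$.

An $\F_p$-algebra is $F$-finite if its Frobenius is finite. A Noetherian $F$-finite ring is excellent and of finite dimension \cite{Kunz}. We write $L\Omega^i_A$ for the $i$-th derived exterior power of the cotangent complex $L_{A/\Z}$, and $L\Omega_A^i/p$ for the cofibre of multiplication by $p$ on it.

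Henselian pairs $(A,I)$ are stable under products, quotients and shrinking of $I$, and the property depends only on the non-unital ring $I$ \cite{Gabber}. For such a pair, an $A/I$-point of a smooth affine $A$-scheme lifts to an $A$-point. We refer to this as Hensel's lemma.

\section{The injectivity assertions and their limits}

In this section we relate Theorem \ref{thm:B} to the assertions of \cite[\S2]{KM}, and then give three counterexamples. Let $A$ be a Noetherian ring, $I$ an ideal, and $U=\Spec A\setminus V(I)$. Let $X\to\Spec A$ be proper and an isomorphism over $U$, and put $rY=X\times_AA/I^r$ and $Y=1Y$. In \cite{KM} the ring $A$ is local and $X$ is regular. The assertions are that the following maps are injective for $r\gg0$:
\begin{enumerate}
\item[(1)$_n$] $K_n(A)\to K_n(A/I^r)\oplus K_n(X)$;
\item[(2)$_n$] $K_n(A,I)\to K_n(A/I^r,I/I^r)\oplus K_n(X,Y_\red)$;
\item[(3)$_n$] $K_n(A)\to K_n(A/I^r)\oplus K_n(U)$;
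\item[(4)$_n$] $K_n(X)\to K_n(rY)\oplus K_n(U)$.
\end{enumerate}

\begin{lem}\label{lem:implications}
Take all $K$-groups with $\Z/m$-coefficients. Suppose that, for some $r$, every element of $K_n(A,I^r)$ which dies in $K_n(U)$ dies in $K_n(A,I)$. Then \textup{(1)$_n$--(4)$_n$} hold.
\end{lem}

\begin{proof}
An element of the kernel in (1)$_n$, (2)$_n$ or (3)$_n$ comes from $K_n(A,I^r)$ and dies on $U$, so it is zero. An element of the kernel in (4)$_n$, with a sufficiently large index $r'$, comes from $K_n(X,r'Y)$. By pro cdh descent \cite[Thm.~A]{KST} it therefore comes from $K_n(A,I^r)$, and the same argument applies.
\end{proof}

\begin{exm}[The henselian hypothesis]\label{ex:node}
Let $A$ be the local ring at the node of an integral curve over an algebraically closed field, and let $\zeta$ be a root of unity of prime order $\ell$. Choose a unit $u$ of the normalization of $A$ with values $1$ and $\zeta$ at the two points over the node. Then $u^\ell$ lies in $A^\times$. It is not an $\ell$-th power there, since no $\zeta^iu$ lies in $A$. But it is an $\ell$-th power in $\Frac A$ and in each $A/\fm^r$. So the conclusion of Theorem \ref{thm:A} fails for $K_1(A;\Z/\ell)=A^\times/\ell$.
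\end{exm}

\begin{exm}[Integral coefficients]\label{ex:cusp}
Let $S$ be the surface $xyz+x^4+y^4+z^4=0$ over $\Q$, and let $A$ be its completed local ring at the origin. We claim that $K_3(A)$ has an element of infinite order which dies on the punctured spectrum and in every Artinian $A$-algebra.

Blowing up the origin resolves this normal singularity, and the exceptional fibre $Y$ is a triangle of lines. Let $v$ be a vertex. The Mayer--Vietoris sequences in homotopy $K$-theory, for the normalization of $Y$ and for the blow-up, give $K_*(\Q)$-linear maps
\[
K_j(v)\xrightarrow{\ \delta\ }KH_{j-1}(Y)\xrightarrow{\ \partial\ }KH_{j-2}(\cO_{S,0}).
\]
In dimension two we have $K_{-2}=KH_{-2}$ \cite{KST}, so $\gamma=\partial\delta(1)$ lies in $K_{-2}(\cO_{S,0})$. Choose $\beta\in K_5(\Q)$ of infinite order and put $\xi=\gamma\beta\in K_3(A)$. Since $K_{-2}$ vanishes on regular schemes and on Artinian rings, $\xi$ dies where claimed.

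Suppose that $e\xi=0$ with $e\ge1$. By Popescu's theorem and Hensel's lemma, the $K$-groups of the henselization $\cO_{S,0}^h$ inject into those of $A$. So $e\gamma\beta$ vanishes on a Nisnevich neighbourhood of the origin, which we take to be smooth elsewhere. Let $W\supset Y$ be its blow-up. Then $e\delta\beta\in KH_4(Y)$ comes from $K_4(W)$.

Beilinson's regulator is induced by a map of motivic spectra \cite{HS}. For varieties $Z$ of dimension at most two, its weight three component therefore gives maps
\[
KH_j(Z)\To H^{5-j}(Z(\C),\C/\R(3))
\]
which are compatible with Mayer--Vietoris sequences. By Borel's theorem $\beta$ has non-zero regulator, and hence so has $e\delta\beta$. But $H^1(W(\C),\Q)\to H^1(Y(\C),\Q)$ is zero, because the source has weights $\ge1$ and the target has weight $0$. This contradiction proves the claim.
\end{exm}

\begin{exm}[Assertion (4)$_3$]\label{ex:A2}
By \cite{PvS} there is a complex surface with an $A_2$-singularity whose local ring $A$ is factorial. Let $I=\fm$ and let $X$ be the blow-up of $\fm$. It is regular, $Y=E_1\cup E_2$, and $\Pic X$ is free on $E_1,E_2$. The line bundle $\cL=\cO(E_1+2E_2)$ has degrees $0$ and $-3$ on $E_1$ and $E_2$. As the singularity is rational, $\Pic(rY)=\Z^2$, so $[\cL]-1$ is divisible by $3$ in $K_0(rY)$. Let $\beta\in K_3(\C)$ have order $3$. Then $\xi=([\cL]-1)\beta\in K_3(X)$ dies on $U$ and on every $rY$.

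Suppose that $\xi=0$. Then $\xi$ vanishes on some smooth surface $W$ of which $X$ is a localization. The Chern class $c_2(\beta)\in\C/\Z(2)$ has order $3$, and the product formula for Chern classes in Deligne cohomology gives
\[
0=c_3(\xi)=-2\,c_1(\cL)\,c_2(\beta)\in H^2(W(\C),\C/\Z(3)).
\]
Thus $c_1(\cL)\in H^2(W(\C),\Z(1))$ is divisible by $3$ modulo torsion. Every torsion class in this group is $c_1$ of a torsion line bundle. By the Kummer sequence, $\cL$ is therefore a cube in $\Pic W$ modulo torsion. This is impossible in $\Pic X$, so (4)$_3$ fails.
\end{exm}

\section{Unipotent sheaves and topological cyclic homology}

This section contains the main technical work. Fix a prime $p$. For a ring $A$, let $\RP_A$ be the category of flat $A$-algebras $B$ which are \emph{relatively perfect}, meaning that the relative Frobenius of $B/pB$ over $A/pA$ is an isomorphism. This category is closed under filtered colimits and under passage to \'etale algebras, and we give it the \'etale topology. (We tacitly bound cardinalities.) For $B\in\RP_A$ the cotangent complex of $B/pB$ over $A/pA$ vanishes, since the relative Frobenius acts on it both bijectively and as zero.

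\subsection{Unipotent sheaves}
Let $T$ be a Noetherian $F$-finite domain of characteristic $p$, with fraction field $L$. To \emph{shrink} $T$ is to replace it by $T[1/g]$ with $g\neq0$. After shrinking, the Frobenius of $T$ is finite and free.

Let $X$ be an affine $T$-scheme of finite type, and let $h_X$ be its sheaf of points on $\RP_T$. Let $X_j$ be the Weil restriction of $X$ along the $j$-th power of the Frobenius of $T$. It is affine of finite type, it is smooth if $X$ is, and its formation commutes with fibre products and with shrinking. The relative Frobenius gives natural maps $X_{j+1}\to X_j$, which induce isomorphisms $h_{X_{j+1}}\cong h_{X_j}$. The limit $X_\infty=\varprojlim X_j$ is relatively perfect over $T$ \cite[\S1]{Kato86}. So if $X$ is smooth, then $\cO(X_\infty)$ lies in $\RP_T$ and represents $h_X$.

By a \emph{unipotent group} we mean a smooth affine commutative group scheme killed by a power of $p$. An abelian sheaf on $\RP_T$ is \emph{generically unipotent} if, after shrinking $T$, it has a finite filtration whose graded pieces are of the form $h_G$ for unipotent groups $G$.

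\begin{lem}\label{lem:kercoker}
Let $G,H$ be unipotent groups over $T$ and let $u:h_G\to h_H$ be a homomorphism. After shrinking $T$, both $\Ker u$ and $\Coker u$ are the sheaves of points of unipotent groups.
\end{lem}

\begin{proof}
By Yoneda's lemma $u$ comes from a homomorphism $G_\infty\to H$, and hence from a homomorphism $G_j\to H$ for some $j$. Replacing $G$ by $G_j$, we may assume that $u$ comes from $G\to H$. Let $N$ be the kernel of this map of group schemes; it need not be smooth.

Work first over $L$. A relatively perfect $L$-algebra $C$ is geometrically reduced. Indeed, its Frobenius is the injection $C\to C\otimes_LL^{1/p}$ followed by an isomorphism $C\otimes_LL^{1/p}\cong C$, so both rings are reduced. The schematic image $N'$ of $N_\infty\to N$ is therefore a smooth subgroup. Its ideal is finitely generated, so $N_j\to N$ factors through $N'$ for some $j$.

Put $Q=G/N'$, and let $Z=G_j/N_j$ be the image of $G_j\to H_j$. These groups are smooth. The map $G_j\to Q$ kills $N_j$, so there is a commutative diagram
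\[
\begin{CD}
G_j@>>>Z@>{\subseteq}>>H_j\\
@VVV@VVV@VVV\\
G@>>>Q@>>>H.
\end{CD}
\]
After shrinking, all these groups and maps extend over $T$, and the maps $G\to Q$ and $H_j\to H_j/Z$ are smooth and surjective with kernels $N'$ and $Z$.

Since $h_{N_j}=h_N$, we get $\Ker u=h_{N'}$. Smooth surjections have sections \'etale locally, so $h_G\to h_Q$ is surjective. The diagram then shows that the image of $u$ is exactly $h_Z\subseteq h_{H_j}=h_H$. Hence $\Coker u=h_{H_j/Z}$.
\end{proof}

\begin{lem}\label{lem:abelian}
Generically unipotent sheaves are closed under kernels, cokernels and extensions.
\end{lem}

\begin{proof}
Extensions are clear. Let $u:\cG\to\cH$ be a map of sheaves with filtrations of lengths $a$ and $b$. We show by induction on $a+b$ that, after shrinking, $\Ker u$ and $\Coker u$ have filtrations of lengths at most $a$ and $b$. The case $a=b=1$ is Lemma \ref{lem:kercoker}.

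If $a>1$, let $\cG'$ be the first step of the filtration, let $u'=u|_{\cG'}$, and let $u'':\cG/\cG'\to\Coker u'$ be the induced map. Then $\Ker u$ is an extension of $\Ker u''$ by $\Ker u'$, and $\Coker u=\Coker u''$. If $b>1$, let $\cH'$ be the first step, and consider $u'':\cG\to\cH/\cH'$ and $u':\Ker u''\to\cH'$. Then $\Ker u=\Ker u'$, and $\Coker u$ is an extension of $\Coker u''$ by $\Coker u'$. In both cases the inductive hypothesis applies to $u'$ and $u''$.
\end{proof}

\begin{lem}\label{lem:hensel}
Let $\cG$ be generically unipotent. After shrinking $T$, the following hold.
\begin{enumerate}
\item[(i)] If $C\to C'$ is an injective map in $\RP_T$, then $\cG(C)\to\cG(C')$ is injective.
\item[(ii)] If $(C,J)$ is a henselian pair with $C,C/J\in\RP_T$, then the fibre of $R\Gamma(C,\cG)\to R\Gamma(C/J,\cG)$ is concentrated in degree zero.
\end{enumerate}
\end{lem}

\begin{proof}
Both properties pass to extensions, so assume that $\cG=h_G$. Then (i) holds because $G$ is affine.

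The generic fibre of $G$ embeds in a product of groups of truncated Witt vectors \cite[V, \S1]{DG}, and a quotient of a split unipotent group is split. After shrinking there is thus an exact sequence $0\to G\to G^0\to G^1\to0$, with $G^0\to G^1$ smooth, in which $G^0$ and $G^1$ are iterated extensions of copies of $\mathbb G_a$. These two groups have no higher cohomology on affine schemes, and the maps $G^i(C)\to G^i(C/J)$ are surjective. Write $G^i(J)$ for their kernels. The fibre in (ii) is the complex $G^0(J)\to G^1(J)$ in degrees $0$ and $1$. The fibre of $G^0$ over an element of $G^1(J)$ is a smooth affine $C$-scheme, and it has the point $0$ modulo $J$. By Hensel's lemma the differential is surjective.
\end{proof}

\subsection{Topological cyclic homology}
Fix $s\ge1$. We write $\mathcal T=TC(-;\Z/p^s)$ and $\mathcal T_n=\pi_n\mathcal T$. This functor commutes with filtered colimits \cite[Thm.~G]{CMM}, and it vanishes on $\Z[1/p]$-algebras. Apart from its comparison with $K$-theory, we only need the following known result.

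\begin{thm}\label{thm:AMMN}
For each $N$ there is a map $\mathcal T\to E$ of functors on commutative rings, with $N$-connective fibre, such that $E$ is obtained from the functors $L\Omega^i/p$ by finitely many shifts and cofibres.
\end{thm}

Indeed, $TC(-;\Z_p)$ has a motivic filtration whose graded pieces are the syntomic complexes $\Z_p(j)[2j]$, $j\ge0$ \cite{BMS}, and whose $j$-th step is $(j-1)$-connective \cite[Thm.~5.1]{AMMN}. Each $\Z_p(j)/p$ is the fibre of a map between finite truncations of the Nygaard filtration modulo $p$ \cite[\S5]{AMMN}, and those are finite extensions of shifts of the $L\Omega^i/p$ \cite[Rem.~5.5.8]{BL}. See \cite[\S5]{BEM} for a summary.

For the rest of this section, $A$ is a Noetherian ring with $A/pA$ $F$-finite.

\begin{lem}\label{lem:basechange}
The homotopy groups of $L\Omega^i_A/p$ are finitely generated $A/pA$-modules, and $L\Omega^i_B/p\simeq(L\Omega^i_A/p)\otimes_AB$ for all $B\in\RP_A$.
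\end{lem}

\begin{proof}
Put $\bar A=A/pA$. The complex $L_{\bar A/\F_p}$ has finitely generated homotopy groups \cite[\S3]{DM}, and so has $L_{\bar A/A}$. By transitivity the same is true of $L_{A/\Z}\otimes^L_A\bar A$, and hence of its exterior powers. Also $L_{B/A}\otimes^L_A\bar A=0$, so $L\Omega^i_A\otimes_AB\to L\Omega^i_B$ becomes an equivalence after applying $-\otimes_A^L\bar A$. Both claims follow, since $A\otimes^L_\Z\F_p$ has only two homotopy groups and they are finitely generated $\bar A$-modules.
\end{proof}

Let $P=\prod_{c\ge1}A$. For a finitely generated $A$-module $M$ we have $M\otimes_AP=\prod_cM$. So $P$ is flat. Taking for $M$ the Frobenius pushforward of $A/pA$ shows that $P\in\RP_A$.

\begin{lem}\label{lem:products}
Let $\mathbf a=(a_c)\in P$ be a sequence of non-zero-divisors, which may be units. Then $\mathcal T(P,\mathbf a)\to\prod_c\mathcal T(A,a_c)$ is an equivalence.
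\end{lem}

\begin{proof}
Products preserve connectivity, so by Theorem \ref{thm:AMMN} it is enough to treat the functors $L\Omega^i/p$. Lemma \ref{lem:basechange} gives $L\Omega^i_P/p\simeq\prod_cL\Omega^i_A/p$. The transitivity filtration on $L\Omega^i_{P/\mathbf a}$ has graded pieces $L\Omega_P^{i-b}\otimes^L_PP/\mathbf a\,[b]$ for $0\le b\le i$. It is compatible with the analogous filtrations for the rings $A/a_c$. So $L\Omega^i_{P/\mathbf a}/p\simeq\prod_cL\Omega^i_{A/a_c}/p$ as well.
\end{proof}

\begin{prop}\label{prop:generic}
Suppose that $A$ has a nilpotent prime ideal $\fp$ containing $p$, and fix $n$. There is $g\in A\setminus\fp$ with the following property. Let $(B,J)$ be a henselian pair and let $B\to B'$ be a map of $A$-algebras which is injective modulo $\fp$. If $B$, $B/J$ and $B'$ lie in $\RP_{A[1/g]}$, then
\[
\mathcal T_n(B,J)\To\mathcal T_n(B')
\]
is injective.
\end{prop}

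\begin{proof}
Call a functor from $\RP_A$ to spectra \emph{coherent} if it is obtained by finitely many shifts and cofibres from the functors $B\mapsto M\otimes_AB$, where $M$ is a finitely generated $A/pA$-module. Coherent functors are \'etale sheaves of spectra, and their homotopy lies in a bounded range of degrees. Call a functor \emph{approximable} if, for each $N$, it maps to a coherent functor with $N$-connective fibre. By Lemma \ref{lem:basechange} and truncation, $L\Omega^i/p$ is approximable.

Approximable functors are closed under cofibres. Indeed, given $E_1\to E_2$, choose an approximation $E_2\to E_2'$. Then choose an approximation $E_1\to E_1'$ whose fibre lies in degrees above the homotopy of $E_2'$, and above $N$. The map $E_1\to E_2'$ factors through $E_1'$, and the cofibre of $E_1'\to E_2'$ approximates that of $E_1\to E_2$. By Theorem \ref{thm:AMMN}, $\mathcal T$ is therefore approximable. So it suffices to prove the proposition with $\mathcal T$ replaced by a coherent functor $E$.

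Put $T=A/\fp$. Reduction modulo $\fp$ is an equivalence $\RP_A\to\RP_T$ which respects the \'etale topologies. This is Kato's canonical lifting \cite[\S1]{Kato82}: objects and morphisms lift uniquely along nilpotent thickenings because their cotangent complexes vanish. Thus $E$ is a sheaf on $\RP_T$.

After shrinking $T$, the modules $\fp^iM/\fp^{i+1}M$ are free. By flatness, the sheaf $B\mapsto M\otimes_AB$ is then an iterated extension of copies of $h_{\mathbb G_a}$. Lemma \ref{lem:abelian} now shows that the finitely many non-zero homotopy sheaves $\cE_i$ of $E$ are generically unipotent. Choose $g$ so that Lemma \ref{lem:hensel} holds for all of them over $T[1/g]$.

The Postnikov filtration of the sheaf $E$ induces a finite filtration on $E(B,J)$. By Lemma \ref{lem:hensel}(ii), its $i$-th graded piece is concentrated in degree $i$. Hence
\[
\pi_nE(B,J)=\Ker\big(\cE_n(B)\to\cE_n(B/J)\big).
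\]
By Lemma \ref{lem:hensel}(i) this group injects into $\cE_n(B')$. The injection factors through $\pi_nE(B')$, which completes the proof.
\end{proof}

\section{The main results}

\subsection{Proof of Theorem \ref{thm:B}}
The conclusion of the theorem persists when $\Sigma$ and $r$ are enlarged, so we may assume that $m=p^s$. Throughout this subsection all $K$-groups have $\Z/p^s$-coefficients, and $n\ge1$ is fixed. We begin with a principal ideal.

\begin{prop}\label{prop:principal}
Let $A$ be a Noetherian ring with $A/pA$ $F$-finite, and let $\fp$ be a minimal prime. There is $g\in A\setminus\fp$ with the following property. For each $f\in gA\setminus\fp$ such that $(A,fA)$ is henselian, there is $c\ge1$ such that:
\begin{enumerate}
\item[(i)] if $p\in\fp$, every element of $K_n(A,f^c)$ which dies in $K_n(A_\fp)$ dies in $K_n(A,f)$;
\item[(ii)] if $p\notin\fp$, every element of $K_n(A,f^c)$ dies in $K_n(A,f)$.
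\end{enumerate}
\end{prop}

\begin{proof}
Let $A'$ be the image of $A$ in $A_\fp$. Some element outside $\fp$ kills the kernel of $A\to A'$. If $f\notin\fp$ is a multiple of this element, then $fA\to fA'$ is bijective. Pro excision \cite[Corol.~0.4]{Morrow18} then gives $\{K_n(A,f^c)\}_c\cong\{K_n(A',f^c)\}_c$. So the statement for $A'$, applied to a large power of $f$, implies the statement for $A$. We may therefore assume that $A\subseteq A_\fp$. Then $\fp$ is nilpotent, and the elements outside $\fp$ are non-zero-divisors.

In case (i) take $g$ from Proposition \ref{prop:generic}, and in case (ii) take $g=p$. The trace maps $K_n(A,f^c)\to\mathcal T_n(A,f^c)$ are isomorphisms \cite[Thm.~A]{CMM}. Suppose that no $c$ works. Then for each $c\ge1$ there is $y_c\in\mathcal T_n(A,f^c)$ which does not die in $\mathcal T_n(A,f)$, and which in case (i) dies in $\mathcal T_n(A_\fp)$. Put
\[
R=\prod_cA\Big/\bigoplus_cA,\qquad J=\bigcap_{k\ge1}f^kR,\qquad B=R[1/f],\qquad B'=\prod_cA_\fp\Big/\bigoplus_cA_\fp .
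\]
The ring $R$ is the filtered colimit of the products $\prod_{c\ge c_0}A$, so $R\in\RP_A$. Likewise $B'\in\RP_{A_\fp}$. The ideal $J$ consists of the classes of the sequences which tend to zero $f$-adically. Since $f$ is a non-zero-divisor in $R$, it acts bijectively on $J$, and so $J$ is also an ideal of $B$. The pair $(R,fR)$ is henselian; hence so are $(R,J)$ and $(B,J)$.

\smallskip
\emph{Step 1: $R/J$ lies in $\RP_A$.} Let $\mathfrak a$ be an ideal of $A$. An element of $\mathfrak aR\cap J$ is represented by a sequence $x_c\in\mathfrak a\cap f^{e(c)}A$ with $e(c)\to\infty$. By the Artin--Rees lemma there is a constant $e_0$ with $x_c\in f^{e(c)-e_0}\mathfrak a$ for large $c$. So $\mathfrak aR\cap J=\mathfrak aJ$. Since $R$ is flat over $A$, this proves that $R/J$ is flat.

Each element of $J$ is a multiple of a sequence $(f^{e(c)})$ with $e(c)\to\infty$, and so it is a multiple of the $p$-th power of $(f^{\lfloor e(c)/p\rfloor})\in J$. Thus $J$ is generated by the $p$-th powers of its elements. It follows that $R/J$, like $R$, is relatively perfect.

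\smallskip
\emph{Step 2: $\mathcal T(R,J)\to\mathcal T(B,J)$ is an equivalence.} By Theorem \ref{thm:AMMN} it is enough to prove this for $L\Omega^i$. The map $R\to R/J$ becomes an equivalence after applying $-\otimes_R^LR/f$. So $f$ acts invertibly on $L_{(R/J)/R}$, as well as on $J$. By the transitivity filtration it acts invertibly on the fibre of $L\Omega^i_R\to L\Omega^i_{R/J}$. That fibre is therefore equal to its localization at $f$, which is the fibre of $L\Omega^i_B\to L\Omega^i_{B/J}$.

\smallskip
\emph{Step 3: the contradiction.} Let $\mathbf f=(f^c)_c\in P$. By Lemma \ref{lem:products}, the $y_c$ define an element of $\mathcal T_n(P,\mathbf f)$. Since $\mathbf f$ maps into $J$, we obtain an element $y\in\mathcal T_n(R,J)$. Lemma \ref{lem:products} and passage to the colimit also give
\[
\mathcal T_n(R,f)=\prod_c\mathcal T_n(A,f)\Big/\bigoplus_c\mathcal T_n(A,f),\qquad
\mathcal T_n(B')=\prod_c\mathcal T_n(A_\fp)\Big/\bigoplus_c\mathcal T_n(A_\fp).
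\]
By the first formula $y$ does not die in $\mathcal T_n(R,f)$. So $y$ is a non-zero element of $\mathcal T_n(R,J)=\mathcal T_n(B,J)$.

In case (ii) this is absurd, since $p$ is invertible in $B$. In case (i), the second formula shows that $y$ dies in $\mathcal T_n(B')$. By Step 1 the rings $B$, $B/J$ and $B'$ lie in $\RP_{A[1/g]}$. Modulo $\fp$, the map $B\to B'$ is the inclusion
\[
\Big(\prod_cA/\fp\Big/\bigoplus_cA/\fp\Big)[1/f]\ \subseteq\ \prod_ck(\fp)\Big/\bigoplus_ck(\fp).
\]
This contradicts Proposition \ref{prop:generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Noetherian induction we may assume the theorem for all henselian pairs whose ring is a proper quotient of $A$. If $I$ is nilpotent, choose $r$ with $I^r=0$. Otherwise there is a minimal prime $\fp\not\supseteq I$. Take $g$ as in Proposition \ref{prop:principal}, choose $f\in gI\setminus\fp$, and let $c$ be the resulting integer.

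Put $\bar A=A/f^c$ and $\bar I=I^c\bar A$. The pair $(\bar A,\bar I)$ is henselian and $f^c\ne0$, so the inductive hypothesis provides a set $\bar\Sigma$ and an integer $\bar r$. Let $\Sigma$ be $\bar\Sigma$, together with $\fp$ if $p\in\fp$. Choose $r\ge c\bar r$ with $\fp^rA_\fp=0$.

Let $x\in K_n(A,I^r)$ die in $K_n(A_\fq/\fq^r)$ for all $\fq\in\Sigma$. Its image in $K_n(\bar A,\bar I^{\bar r})$ dies in $K_n(\bar A_\fq/\fq^{\bar r})$ for all $\fq\in\bar\Sigma$, and hence in $K_n(\bar A,\bar I)$. In view of the exact sequence
\[
K_n(A,f^c)\To K_n(A,I^c)\To K_n(\bar A,\bar I),
\]
the image of $x$ in $K_n(A,I^c)$ comes from some $z\in K_n(A,f^c)$. If $p\in\fp$, then $z$ dies in $K_n(A_\fp)$, because $x$ does. In either case Proposition \ref{prop:principal} shows that $z$ dies in $K_n(A,f)$. Therefore $x$ dies in $K_n(A,I)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:C}}
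Here all $K$-groups have $\Z/m$-coefficients. An element of $K_n(A)$ which dies in $K_n(A/I^r)$ comes from $K_n(A,I^r)$. So Theorem \ref{thm:B} shows that
\begin{equation}\label{eq:inj}
K_n(A)\To K_n(A/I^r)\oplus\bigoplus_{\fp\in\Sigma}K_n(A_\fp/\fp^r)
\end{equation}
is injective. Taking for $I$ the maximal ideal proves Theorem \ref{thm:A}.

Part (i) of the corollary follows from Theorem \ref{thm:B} and Lemma \ref{lem:implications}, because $\Sigma\subseteq U$. In part (ii), each $A_\fp$ with $\fp\in\Sigma$ is an unramified regular local ring. So $K_n(A_\fp)\to K_n(\Frac A)$ is injective \cite[Corol.~5.7]{Skalit}, and the claim follows from \eqref{eq:inj}.

For (iii), let $n\ge2$ and apply Theorem \ref{thm:B} to the pair $(A,I^r)$ in degree $n-1$. We obtain $r'\geq r$ such that every element of $K_{n-1}(A,I^{r'})$ which dies in $K_{n-1}(A)$ dies in $K_{n-1}(A,I^r)$. This applies to the boundary of any class in $K_n(A/I^{r'})$. So the image of that class in $K_n(A/I^r)$ lifts to $K_n(A)$. For $n=1$ the map $K_1(A)\to K_1(A/I^r)$ is already surjective.

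In particular, the systems $\{K_n(A/I^r)\}_r$ satisfy the Mittag-Leffler condition. If $A$ is complete, then its connective $K$-theory modulo $m$ is the homotopy limit of that of the rings $A/I^r$ \cite[Thm.~F]{CMM}. The Milnor sequence gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:D}}
From now on $K$-groups are integral unless indicated otherwise. We must show that the $p$-primary torsion of $K_n(A)$ has bounded exponent, so that it is visible modulo a single power of $p$. Let $\tilde K$ be the fibre of $K\to KH$. On $\F_p$-schemes its homotopy groups are $p$-primary torsion \cite{Weibel}. The next lemma uses alterations in the manner of \cite{Kelly}.

\begin{lem}\label{lem:bounded}
If $X$ is a separated, Noetherian, $F$-finite $\F_p$-scheme, then each group $\pi_j\tilde K(X)$ has bounded exponent.
\end{lem}

\begin{proof}
An abelian group $G$ has bounded exponent if and only if $G^{\mathbb N}\otimes\Q=0$. So we must show that $\Phi(X)=\big(\prod_{\mathbb N}\tilde K(X)\big)\otimes\Q$ vanishes. The functor $\Phi$ has the following properties.
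\begin{itemize}
\item It satisfies Zariski descent and vanishes on regular schemes.
\item It is nil-invariant, since the relative $K$-groups of a nilpotent ideal in an $\F_p$-algebra have bounded exponent \cite{GH}.
\item It takes abstract blow-up squares to Cartesian squares. Indeed, let $C_r$ be the total fibre of $\tilde K$ on the square whose centre is thickened to order $r$. The map $\pi_jC_r\to\pi_jC_1$ is zero for $r\gg0$ by \cite[Thm.~A]{KST} and cdh descent for $KH$. Its cokernel has bounded exponent by nil-invariance.
\item If $X'\to X$ is finite flat of constant positive rank, then $\pi_*\Phi(X)\to\pi_*\Phi(X')$ is injective. This follows from the projection formula, since $[\cO_{X'}]$ is invertible in $K_0(X)\otimes\Q$.
\end{itemize}
We use induction on $d=\dim X$. By the second and third properties we may assume that $X$ is integral, and that $\Phi$ inverts all proper birational maps of integral schemes of dimension $d$. An alteration $X'\to X$ becomes finite flat after blowing up $X$ and taking the strict transform, by Raynaud--Gruson. So it induces an injection on $\pi_*\Phi$. It now suffices to show that $\varinjlim\pi_*\Phi(X')=0$, where $X'$ runs over the alterations of $X$ with function field inside a fixed algebraic closure.

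Let $\mathcal F_b$ be the Zariski sheafification of $\pi_b\Phi$. The descent spectral sequences $H^a(X',\mathcal F_b)\Rightarrow\pi_{b-a}\Phi(X')$ are supported in $0\le a\le d$. The colimit of their $E_2$-terms is the cohomology of the spectral space $\varprojlim X'$ with coefficients in the colimit of the sheaves $\mathcal F_b$ \cite[Tag 0A37]{Stacks}. We claim that this sheaf is zero. Let $W\subseteq X'$ be a non-empty open set. By Gabber's weak local uniformization \cite[Exp.~VII, Thm.~1.1, and Exp.~II, \S3]{ILO}, there is an alteration of $W$ which is covered by open sets whose maps to $W$ factor through regular schemes. All classes in $\pi_b\Phi(W)$ die on these open sets. By Nagata's theorem the alteration extends to one of $X'$. This proves the claim and the lemma.
\end{proof}

Let $\phi$ be the endomorphism of $K$-theory induced by the absolute Frobenius.

\begin{lem}\label{lem:weights}
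Let $A$ be a local $\F_p$-algebra and let $n\ge1$. Suppose that $I=A$ or that $(A,I)$ is henselian. Then $K_n(A,I)$ is killed by a power of $\prod_{j=0}^n(\phi-p^j)$.
\end{lem}

\begin{proof}
Let $B$ be a local ring of a smooth $\F_p$-algebra. The $\gamma$-filtration on $K_b(B)$ vanishes beyond its $b$-th step \cite{Soule}, and $\phi$ is the Adams operator $\psi^p$ \cite{Hiller}. So the displayed product kills $K_b(B)$ for $b\le n$.

The connective $K$-theory of a local $\F_p$-algebra $C$ is the colimit of $K(B)$ over all local maps $B\to C$ from such rings $B$ \cite[Appendix A]{EHKSY}. Let $K^{>n}(C)$ and $K^{\le n}(C)$ be the corresponding colimits of $\tau_{>n}K(B)$ and $\tau_{\le n}K(B)$. If $(A,I)$ is henselian, every $B\to A/I$ lifts to $A$, so $K^{>n}(A)\to K^{>n}(A/I)$ is surjective on $\pi_{n+1}$. In both cases $K^{>n}(A,I)$ is thus $(n+1)$-connective, and $K_n(A,I)=\pi_nK^{\le n}(A,I)$. The latter group has a finite filtration by subquotients of derived colimits of the functors $K_b$ with $b\le n$. The lemma follows.
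\end{proof}

For a Noetherian $\F_p$-algebra $C$ of dimension at most $d$, we will use the cdh descent spectral sequence
\begin{equation}\label{eq:cdh}
H^a_{\mathrm{cdh}}(C,\mathcal K_b)\Longrightarrow KH_{b-a}(C),\qquad 0\le a\le d,
\end{equation}
with $\Z/p^s$- or $\Q$-coefficients \cite[Thm.~6.3]{KST}. The stalks of $\mathcal K_b$ are the $K$-groups of henselian valuation rings $V$. By Kelly and Morrow \cite{KeM}, the map $K_b(V)\to K_b(\Frac V)$ is injective and $K_b(V;\Z/p^s)\cong W_s\Omega^b_{V,\log}$. In particular, $\phi$ acts on $K_b(V;\Z/p^s)$ as multiplication by $p^b$.

\begin{prop}\label{prop:torsion}
Let $A$ be as in Theorem \ref{thm:D}, let $I$ be any ideal, and let $n\ge1$. Then the $p$-primary torsion subgroup of $K_n(A,I)$ has bounded exponent.
\end{prop}

\begin{proof}
Apply \eqref{eq:cdh} to $A$ and $A/I$. It shows that $KH_{n+1}(A,I;\Z/p^s)$ is killed by $Q_1(\phi)$, where $Q_1$ is a monic integral polynomial, independent of $s$, whose roots are powers $p^j$ with $j>n$. By Lemma \ref{lem:weights}, $K_n(A,I)$ is killed by $Q_2(\phi)$, where the roots of $Q_2$ are powers $p^j$ with $j\le n$. The ideal $(Q_1,Q_2)$ of $\Z[t]$ therefore contains an integer $e\neq0$.

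If $x\in K_n(A,I)$ is killed by $p^s$, it lifts to $K_{n+1}(A,I;\Z/p^s)$. So its image in $KH_n(A,I)$ is killed by both polynomials, and hence by $e$. Thus $ex$ comes from $\pi_n\tilde K(A,I)$, which has bounded exponent by Lemma \ref{lem:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
If $p^s$ kills the $p$-primary torsion of $K_n(A,I)$, then this torsion injects into $K_n(A,I)/p^s\subseteq K_n(A,I;\Z/p^s)$.

(i) Apply this remark with $I=A$. Take $\Lambda$ from Theorem \ref{thm:A} with $m=p^s$, and include the maximal ideal $\fm$ among the $\fp_i$. Then the $p$-primary torsion of $K_n(A)$ injects into $K_n(\Lambda)$.

The residue field $k$ is a filtered colimit of smooth $\F_p$-algebras, so $K_{n+1}(A)\to K_{n+1}(k)$ is surjective by Hensel's lemma. Hence the kernel of $K_n(A)\to K_n(k)$ is $K_n(A,\fm)$. By rigidity \cite{Gabber}, this group has no torsion of order prime to $p$.

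(ii) If $I=A$ there is nothing to prove. Otherwise, choose $s$ by Proposition \ref{prop:torsion}, and then choose $r$ such that (2)$_n$ holds with $\Z/p^s$-coefficients. Let $x$ lie in the kernel of the integral map. It dies in $KH_n(X,Y_\red)\cong KH_n(A,I)$, so it is $p$-primary torsion. It also dies in $K_n(A,I;\Z/p^s)$. Hence $x=0$.

(iii) Parshin's conjecture implies that $K_b(L)\otimes\Q$ is spanned by symbols for every field $L$ of characteristic $p$ \cite{Geisser}. So $\phi$ acts as $p^b$ on $\mathcal K_b\otimes\Q$. We have $K_n(A)\otimes\Q=KH_n(A)\otimes\Q$. Comparing the eigenvalues of $\phi$ in \eqref{eq:cdh} with Lemma \ref{lem:weights}, we see that this group injects into $H^0_{\mathrm{cdh}}(A,\mathcal K_n\otimes\Q)$. By the injectivity theorem for valuation rings, it therefore injects into $\prod_\fp K_n(k(\fp))\otimes\Q$, where each factor is rationalized separately.

Since $A$ is excellent, its spectrum is a finite union of regular integral locally closed subschemes. By Gersten's conjecture for their local rings \cite{Panin}, a class which dies at their generic points dies at all points. Add these generic points to the primes chosen in (i). The kernel of $K_n(A)\to K_n(\Lambda)$ is then torsion, and so it vanishes by (i).
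\end{proof}

\end{document}
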